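\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Junctions have finite measure]{The junctions in thresholding and in
mean curvature flow have finite measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an a priori estimate on the size of the junctions in multi-phase mean
curvature flow in $\R^d$. At almost every time their $(d-2)$-dimensional
measure, weighted by their angles, is bounded in terms of the energy and the
dissipation. This holds for every Brakke flow of codimension one, whatever its
multiplicity. It also holds for every limit of the thresholding scheme with
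pair-dependent surface tensions and mobilities, with no assumption on the
convergence of the energies; for $d\ge5$ this case involves a further weight,
which is positive outside a set of codimension four. For stationary integral
varifolds in the flat torus we find the sharp constant. The main tool is an
identity for the logarithm of the Newtonian potential of the energy.
\end{abstract}
\maketitle

\section{Introduction and context}

In a polycrystal, grains meet in pairs along faces and in threes along junction
lines. When grain growth is modeled by mean curvature flow (MCF), the energy only
sees the area of the faces, and the dissipation only their velocity. The aim of
this paper is to show that these two quantities nevertheless control the length
of the junction lines, for weak solutions and past all changes of topology.

\smallskip

A standard algorithm for this flow is the thresholding scheme of Merriman, Bence
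and Osher \cite{MBO}. Esedo\u{g}lu and Otto \cite{EO} recognized it as a minimizing
movements scheme and extended it to general surface tensions, and Salvador and
Esedo\u{g}lu \cite{SE} added general mobilities. Our starting point is the work
\cite{LO} of Laux and Otto, who derive De Giorgi's inequality for the limit of the
scheme; see \cite{LO1,LO2,LL} for other notions of solution and for several
phases. These results assume that the energies converge to the energy of the
limit. The assumption excludes interfaces that collapse onto each other, and it
is the source of all information on the normal. Without it, those papers give a
limiting partition of finite perimeter and no further regularity in space.

\smallskip

Weak solutions in the sense of Brakke \cite{Brakke} do exist unconditionally. For
several phases they were constructed by Kim and Tonegawa \cite{KT}, Stuvard and
Tonegawa \cite{ST}, and Laux and Takasao \cite{LT}; De Gennaro and Stuvard
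\cite{DS} obtain them from minimizing movements in the two-phase case. Collapsed
interfaces are now present as higher multiplicity, and this is where the theory
of junctions has stopped. The results of Taylor \cite{Taylor}, Simon \cite{Simon},
and Tonegawa and Wickramasekera \cite{TW} concern minimizers or classes of
multiplicity one. Only for curves is there a structure theory at higher
multiplicity \cite{AA,KT2}.

\smallskip

The difficulty is already present for stationary integral varifolds. Their
singular set was recently shown to have codimension at least one \cite{OAI}. Naber
and Valtorta \cite{NV} proved that the junction set is countably rectifiable, and
they bound the measure of those points which stay away from being flat on
\emph{all} scales below a given one. A junction inside a thin bundle of sheets
looks flat on larger scales and escapes such a bound. To our knowledge, it was
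not known whether the set of ordinary triple junctions, of density $\frac32$, has
locally finite measure.

\smallskip

We prove that it does, and that the bound survives the presence of a mean
curvature in $L^2$, of time, and of the limit in the thresholding scheme. In the
periodic stationary case the constant is explicit. For instance, a stationary
foam in the unit torus $\T^3$ satisfies
\begin{align*}
\mbox{length of the triple lines}\le\frac{4}{3\sqrt3}\,(\mbox{area})^2.
\end{align*}

\smallskip

Instead of a monotonicity formula centered at one point, we use a quantity that
compares the normals at two points. In this respect the argument resembles the
interaction Morawetz estimate of \cite{CKSTT}. In the stationary case the
underlying quadratic form is the one Tartar \cite{Tartar} used for divergence-free
fields in homogenization. In the plane it is a determinant, and the idea that
such a determinant concentrates at a vertex and measures the polygon of forces is
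due to Serre \cite{Serre}. To absorb a forcing term we combine this form with
Bochner's formula, in the version familiar from the Fisher information; the
latter was applied to measures with bounded divergence, for another purpose, in
\cite{DGPR}. The resulting identity (\ref{identity}), and the fact that the
thresholding energy has the algebraic property (\ref{cone}) needed to exploit it,
are the new ingredients.

\smallskip

Two limitations should be stated. We do not prove that the thresholding energies
converge; our estimates simply do not need it. And we say nothing about singular
points with a flat tangent cone.

\section{Main results and structure of proof}

Let $d\ge2$. We identify functions and measures on $\T^d=\R^d/\Z^d$ with periodic
ones on $\R^d$, write $G_s$ for the centered Gaussian of variance $s$, and use the
Frobenius norm for matrices. Let $N$ be the periodic Green function, normalized by
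\begin{align*}
-\Delta N=\delta_0-1,\qquad\min N=1.
\end{align*}
For a rectifiable $(d-1)$-varifold with weight measure $\lambda$ and unit normal
$\nu$ we set
\begin{align}\label{excess}
X_r(x):=\frac1{r^{2d-2}}\int_{B_r(x)}\int_{B_r(x)}|\nu(y)\wedge\nu(y')|^2\,
d\lambda(y)\,d\lambda(y'),
\end{align}
where $|\nu\wedge\nu'|^2=1-(\nu\cdot\nu')^2$, and
\begin{align*}
X_0(x):=\liminf_{r\downarrow0}X_r(x).
\end{align*}
The function $X_0$ is our weight for junctions. It vanishes where the surface is
smooth, and it is a positive dimensional constant along a triple junction with
angles of $120^\circ$.

\medskip

A partition is a map $\chi$ with values in the standard basis $\{e_1,\dots,e_P\}$
of $\R^P$. If it has finite perimeter, we define $X_r$ and $X_0$ by means of
$\lambda=\frac12\sum_i|\nabla\chi_i|$, the area measure of its interfaces. By the
Cauchy--Schwarz inequality,
\begin{align*}
X_r(x)\ge\min_{|e|=1}\Big(\frac1{2r^{d-1}}\sum_i|e\wedge\nabla\chi_i|(B_r(x))\Big)^2,
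\end{align*}
and the right-hand side is lower semicontinuous in $L^1$. Hence $X_0(x)>0$ if the
blow-ups of $\chi$ at $x$ converge to three or more wedges, with a lower bound
that only depends on their angles.

\medskip

We consider thresholding with the matrix-valued kernel
\begin{align*}
K_h:=\sum_{l=1}^La^l\,G_{\gamma_lh},\qquad\gamma_l>0.
\end{align*}
Each $a^l\in\R^{P\times P}$ is assumed to be a metric on $\{1,\dots,P\}$ that is
negative semi-definite on $(1,\dots,1)^\perp$. Given a partition $\chi^{n-1}$, the
next one is defined by
\begin{align}\label{scheme}
\psi^n:=K_h*\chi^{n-1},\qquad\chi^n\cdot\psi^n=\min_i\psi_i^n,
\end{align}
with ties broken in any measurable way. For $L=1$ this is the scheme of \cite{EO},
which contains that of \cite{MBO,LO}. For $L=2$ it is the scheme of \cite{SE,LL},
in which surface tensions and mobilities can be prescribed separately. We put
$\chi_h(t):=\chi^n$ for $nh\le t<(n+1)h$, and denote the energy density by
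\begin{align*}
\mu_h:=\frac1{\sqrt h}\,\chi_h\cdot K_h*\chi_h.
\end{align*}
Constants $C<\infty$ and $c>0$ depend only on $d$ and on the $a^l,\gamma_l$. A set
is called $r$-separated if its points have mutual distance at least $r$.

\begin{theorem}\label{ThT}
Let $\chi^0$ be a partition of $\T^d$ with
$E_0:=\sum_i\int|\nabla\chi_i^0|<\infty$. Suppose that, along a sequence
$h\downarrow0$,
\begin{align}\label{conv}
\chi_h\to\chi\;\mbox{ in }L^1((0,T)\times\T^d),\qquad
\mu_h\rightharpoonup\mu\;\mbox{ as measures}.
\end{align}
Then $\mu=\mu_t\,dt$; set $u_t:=N*\mu_t$. There is a function $D$ with
$\int_0^TD\,dt\le C(1+T)E_0$ such that for almost every $t$ the partition
$\chi(t)$ has the following properties.

i) For every $r\in(0,\frac14]$ and every $r$-separated set $\{x_k\}\subset\T^d$,
\begin{align}\label{mainT}
\sum_kr^{d-2}\frac{X_r(x_k)}{u_t(x_k)}+\int\frac{X_0}{u_t}\,d\Ha^{d-2}\le D(t).
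\end{align}

ii) If $d\le4$, then $u_t\le D(t)$ everywhere, so that
\begin{align*}
\int X_0\,d\Ha^{d-2}\le D(t)^2.
\end{align*}
If $d\ge5$, then $u_t$ is finite outside a set of Hausdorff dimension at most $d-4$.
\end{theorem}

Assumption (\ref{conv}) only amounts to choosing a subsequence, see \cite{LO1,LL}
for the compactness of $\chi_h$. The first term in (\ref{mainT}) is a regularity
estimate for the normal: at each scale $r$, the number of balls in which it
oscillates by a fixed amount is of the order $r^{2-d}$, as for a polyhedral
partition.

\medskip

For Brakke flows the weight $u_t$ can be dropped in every dimension. By a Brakke
flow we mean a family of measures $\lambda_t$ that are, for almost every $t$, the
weights of rectifiable $(d-1)$-varifolds with normal mean curvature
$H\in L^2_{\rm loc}(\lambda_tdt)$, and that satisfy
\begin{align}\label{brakke}
\int\zeta\,d\lambda_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int
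\big(\partial_t\zeta+H\cdot\nabla\zeta-\zeta|H|^2\big)\,d\lambda_t\,dt
\end{align}
for all $t_1<t_2$ and all test functions $\zeta\ge0$. We write $\Theta$ for the
$(d-1)$-dimensional density.

\begin{theorem}\label{ThB}
Let $(\lambda_t)_{0<t<1}$ be a Brakke flow in $B_1\subset\R^d$ with
$\lambda_t(B_1)\le M$. There is a function $D$ with $\int_{1/2}^1D\,dt\le C(d)M^2$
such that for almost every $t\in(\frac12,1)$, every $r\in(0,\frac1{12}]$, and every
$r$-separated set $\{x_k\}\subset B_{1/4}$,
\begin{align}\label{mainB}
\sum_kr^{d-2}X_r(x_k)+\int_{B_{1/4}}X_0\,d\Ha^{d-2}\le D(t).
\end{align}
If the varifolds are integral, then also
\begin{align}\label{half}
\Ha^{d-2}\big(\{x\in B_{1/4}:\Theta(\lambda_t,x)\in\Z+\tfrac12\}\big)\le C(d,M)\,D(t).
\end{align}
\end{theorem}

The set in (\ref{half}) contains all triple junctions of unit-density sheets.
Theorem \ref{ThB} applies to the flows of \cite{KT,ST,LT,DS}, and to stationary
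varifolds, viewed as static flows. The weight $X_0$ cannot be omitted from
(\ref{mainB}): a plane and a minimal graph close to a small multiple of
${\rm Re}(x_1+ix_2)^n$ have bounded area, but cross along curves of length of
order $n$.

\medskip

In the stationary periodic case we can identify the natural weight. Call a cone a
\emph{book} if it consists of half-hyperplanes with a common boundary, with
conormals $\tau_1,\dots,\tau_n$ in cyclic order and multiplicities $\theta_j$. It is
stationary if and only if $\sum_j\theta_j\tau_j=0$. The vectors $\theta_j\tau_j$ are
then the sides of a convex polygon, the \emph{force polygon}.

Let $J$ be the set of points of the support of a stationary integral varifold at
which no tangent cone is a hyperplane. We use the following result of Naber and
Valtorta \cite{NV}: $J$ is countably $(d-2)$-rectifiable, and at $\Ha^{d-2}$-almost
every $x\in J$ every tangent cone is a book. At such a point, let $\alpha(x)$ be the
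infimum of the areas of their force polygons.

\begin{theorem}\label{ThS}
Let $\lambda$ be the weight of a stationary integral $(d-1)$-varifold in $\T^d$.
With $M:=\lambda(\T^d)$ and $\bar S:=\int\nu\otimes\nu\,d\lambda$ we have
\begin{align}\label{mainS}
2\int_J^*\alpha\,d\Ha^{d-2}\le M^2-|\bar S|^2\le\frac{d-1}dM^2,
\end{align}
where $\int^*$ is the upper integral. In particular,
\begin{align}\label{sharp}
\Ha^{d-2}(\{\Theta\notin\Z\})\le\frac2{\sqrt3}\big(M^2-|\bar S|^2\big),
\end{align}
and the constant in (\ref{sharp}) is optimal.
\end{theorem}

The first two theorems rest on one inequality, which we formulate for an object
more general than a varifold. A \emph{stress} is a triple $(\mu,A,F)$ consisting of
a non-zero finite measure $\mu\ge0$ on $\T^d$, a Borel field $A$ of symmetric
matrices with $|A|\le1$, and a vector field $F\in L^2(\mu)$, such that
\begin{align}\label{balance}
\int(\nabla\cdot\xi-A:\nabla\xi)\,d\mu=-\int F\cdot\xi\,d\mu
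\quad\mbox{for all }\xi\in C^1(\T^d)^d.
\end{align}
A varifold gives a stress with $A=\nu\otimes\nu$ and $F=H$. We write
$M:=\mu(\T^d)$, $S:=A\mu$, and $u:=N*\mu\ge M$. A superscript $s$ denotes convolution
with $G_s$. The central quantity is
\begin{align}\label{q}
q^s(y)&:=\mu^s(y)^2-|S^s(y)|^2\\
&=\iint G_s(y-x)G_s(y-x')\big(1-A(x):A(x')\big)\,d\mu(x)\,d\mu(x').\nonumber
\end{align}
The integrand is non-negative. For a varifold, the bracket equals
$|\nu(x)\wedge\nu(x')|^2$.

\begin{proposition}\label{PrKey}
For every stress and every $s>0$,
\begin{align}\label{key}
\int_{\T^d}\frac{q^s}{u^s}\,dy\le M+\frac23\int|F|^2\,d\mu.
\end{align}
\end{proposition}

Across a single sheet, each of the two terms in (\ref{q}) has an integral of order
$s^{-1/2}$. The content of (\ref{key}) is that their difference remains bounded,
even where many sheets come close.

As a by-product one obtains a rate for the equipartition of energy in the
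Allen--Cahn equation $\partial_tw=\Delta w-\varepsilon^{-2}W'(w)$. Let $e$ be the
energy density and $E$ the initial energy. Suppose, as in Ilmanen's work
\cite{Ilmanen}, that the discrepancy
$\delta:=\varepsilon^{-1}W(w)-\frac\varepsilon2|\nabla w|^2$ is non-negative and that
the density ratios are bounded. Then $\mu=e\,dx$,
$S=\varepsilon\nabla w\otimes\nabla w\,dx$, and
$eF=-\varepsilon\partial_tw\nabla w$ define a stress with
$e|F|^2\le\varepsilon(\partial_tw)^2$. Letting $s\downarrow0$ in (\ref{key}) gives
$\int_0^T\!\int e\,\delta\le(T+\frac23)E\sup u$. Thus $\delta$ is $O(\varepsilon)$ in
$L^1$ on the transition layer, where $e\gtrsim\varepsilon^{-1}$.

\medskip

The first of the following two lemmas turns (\ref{key}) into a geometric
statement. The second one bounds the potential.

\begin{lemma}\label{LePack}
Let $(\mu,A,F)$ be a stress, and let $\lambda\le\Lambda\mu$ be the weight of a
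rectifiable varifold. Then for $r\in(0,\frac14]$ and $r$-separated $\{x_k\}$,
\begin{align}\label{pack}
\sum_kr^{d-2}\frac{X_r(x_k)}{u(x_k)}+\int\frac{X_0}u\,d\Ha^{d-2}
\le C\Lambda^2\Big(M+\int|F|^2d\mu\Big).
\end{align}
\end{lemma}

\begin{lemma}\label{LeHardy}
Let $(\mu,A,F)$ be a stress with $A\ge0$ and $\tr A\le\frac{2d}{d+1}$. Then for all $x$,
\begin{align*}
u(x)\le CM+C\int{\rm dist}(x,y)^{-(d-4)_+}|F(y)|^2\,d\mu(y).
\end{align*}
\end{lemma}

The last proposition is the only place where the scheme enters. It shows that
any limit of thresholding carries a stress, whether or not the energies converge.

\begin{proposition}\label{PrT}
Under the assumptions of Theorem \ref{ThT} we have $\mu=\mu_tdt$ with
$\mu_t(\T^d)\le CE_0$. There are a field $A$ of symmetric matrices and a vector
field $F$ with $\int|F|^2d\mu\le CE_0$ such that, for almost every $t$,
(\ref{balance}) holds for $(\mu_t,A(t),F(t))$, $\sum_i|\nabla\chi_i(t)|\le C\mu_t$, and
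\begin{align}\label{cone}
A\ge0,\qquad\tr A+\lambda_{\max}(A)\le2\qquad\mu_t\mbox{-almost everywhere}.
\end{align}
\end{proposition}

\section{Proofs}

We repeatedly use that $N(x)\le C\,{\rm dist}(x,0)^{-\beta}$ with
\begin{align}\label{beta}
\beta:=\max\{d-2,\tfrac12\}<d-1.
\end{align}

\medskip

{\sc Proof of Theorem \ref{ThT}}.\nopagebreak

Fix a time at which the conclusions of Proposition \ref{PrT} hold. If $\mu_t=0$,
there is no interface and we read the quotients in (\ref{mainT}) as zero.
Otherwise, abbreviating $m:=\lambda_{\max}(A)$, we learn from (\ref{cone}) that
\begin{align*}
|A|^2\le m\tr A\le m(2-m)\le1,
\end{align*}
so that $(\mu_t,A(t),F(t))$ is a stress. Since $m\ge\frac1d\tr A$, we also have
$\tr A\le\frac{2d}{d+1}$. Set $D(t):=C(E_0+\int|F(t)|^2d\mu_t)$. Part i) is Lemma
\ref{LePack} with $\lambda=\frac12\sum_i|\nabla\chi_i(t)|$. Part ii) follows from
Lemma \ref{LeHardy}. For $d\ge5$ we use that the potential of a finite measure
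with kernel $|x|^{4-d}$ is infinite only on a set of vanishing $(d-4)$-capacity,
whose Hausdorff dimension is therefore at most $d-4$.

\bigskip

{\sc Proof of Theorem \ref{ThB}}.\nopagebreak

{\sc Step} 1. Proof of (\ref{mainB}). We need two standard facts on Brakke flows,
see \cite[Chapter 3]{Tonegawa}. Testing (\ref{brakke}) with the square of a cut-off
function gives
\begin{align}\label{H2}
\int_{1/2}^1\int_{B_{1/2}}|H|^2\,d\lambda_t\,dt\le CM,
\end{align}
and the local version of Huisken's monotonicity formula \cite{Huisken} gives
\begin{align}\label{ratio}
\lambda_t(B_r(x))\le CMr^{d-1}\quad\mbox{for }x\in B_{1/2},\ r\le\tfrac14,\ t\in(\tfrac12,1).
\end{align}
Let $\varphi\in C_0^\infty(B_{1/2})$ be $[0,1]$-valued with $\varphi=1$ on $B_{1/3}$.
For almost every $t$ we regard $\mu:=\varphi^2\lambda_t$ as a measure on $\T^d$, which
we may assume to be non-zero. Inserting $\varphi^2\xi$ into the first variation
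of $\lambda_t$, we see that it defines a stress with
\begin{align*}
A=\nu\otimes\nu,\qquad F=H+2(\Id-\nu\otimes\nu)\frac{\nabla\varphi}\varphi.
\end{align*}
Thus $\int|F|^2d\mu\le CM+2\int_{B_{1/2}}|H|^2d\lambda_t$. By (\ref{beta}) and
(\ref{ratio}) we have $u\le CM$. On $B_{1/4}$ and for $r\le\frac1{12}$, the
quantities $X_r$ of $\mu$ and of $\lambda_t$ agree. Hence Lemma \ref{LePack} yields
(\ref{mainB}) with
\begin{align*}
D(t):=CM\Big(M+\int_{B_{1/2}}|H|^2d\lambda_t\Big),
\end{align*}
and the bound on $\int D\,dt$ is (\ref{H2}).

\medskip

{\sc Step} 2. Proof of (\ref{half}). We first note that
\begin{align}\label{smallH}
\lim_{r\downarrow0}r^{2-d}\int_{B_r(x)}|H|\,d\lambda_t=0
\quad\mbox{for }\Ha^{d-2}\mbox{-almost every }x\in B_{1/4}.
\end{align}
Indeed, let $Z$ be the set where the upper limit exceeds some $\delta>0$. The usual
density estimate gives $\delta\Ha^{d-2}(Z)\le C\int_Z|H|d\lambda_t<\infty$. Hence
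$\Ha^{d-1}(Z)=0$, so that the integral vanishes, and with it $\Ha^{d-2}(Z)$.

In view of (\ref{mainB}) and (\ref{ratio}), it suffices to show the following for
each of the finitely many $\Theta\in\Z+\frac12$ with $0<\Theta\le CM$: there is $c>0$
such that $X_0(x)\ge c$ whenever an integral varifold has density $\Theta$ at $x$ and
the limit in (\ref{smallH}) vanishes there.

Suppose not. Rescaling by suitable small radii, we find integral varifolds
$\lambda_k$ in $B_1$ whose first variations tend to zero in mass, for which
$X_1(0)\to0$, and whose density ratios in $B_\rho$ tend to $\Theta$ for all
$\rho\le1$. By Allard's compactness theorem \cite{Allard}, a subsequence converges to
a stationary integral varifold $\lambda$. It has density $\Theta$ at the origin,
and $X_1(0)=0$ by lower semicontinuity. So its normal is $\pm e$ for a fixed unit
vector $e$. Stationarity then says that $\partial_w\lambda=0$ for all $w\perp e$. Being
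integral, $\lambda$ is near the origin a finite sum of parallel hyperplanes with
constant integer multiplicities. This contradicts $\Theta\notin\Z$.

\bigskip

{\sc Proof of Theorem \ref{ThS}}.\nopagebreak

{\sc Step} 1. The global bound. We use the notation (\ref{q}) for the stress
$(\lambda,\nu\otimes\nu,0)$. In terms of Fourier coefficients, (\ref{balance}) reads
$\hat S(k)k=\hat\lambda(k)k$ for $k\in2\pi\Z^d$. Thus $|\hat S(k)|\ge|\hat\lambda(k)|$
for $k\ne0$, and
\begin{align}\label{tartar}
\int_{\T^d}q^s\,dy=\sum_ke^{-s|k|^2}\big(|\hat\lambda(k)|^2-|\hat S(k)|^2\big)
\le M^2-|\bar S|^2.
\end{align}
The second inequality in (\ref{mainS}) follows from $\tr\bar S=M$.

\medskip

{\sc Step} 2. The contribution of a book. For a stationary book $\mathcal C$, the
function $q^1$ only depends on the two coordinates normal to the spine. We claim
that
\begin{align}\label{book}
\int_{\R^2}q^1\,dy=2\times\mbox{area of the force polygon of }\mathcal C.
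\end{align}
Write $\tau_j=(\cos\vartheta_j,\sin\vartheta_j)$ with
$0\le\vartheta_1<\dots<\vartheta_n<2\pi$, and $\vartheta_{jk}:=\vartheta_k-\vartheta_j$.
If $\tau_j$ and $\tau_k$ enclose the angle $\vartheta\in(0,\pi)$, the map
$(a,b)\mapsto a\tau_j-b\tau_k$ has Jacobian $\sin\vartheta$ and sends the positive
quadrant to a sector of opening $\pi-\vartheta$. For the planar Gaussian we thus have
\begin{align*}
\sin^2\vartheta\int_0^\infty\!\!\int_0^\infty G_2(a\tau_j-b\tau_k)\,da\,db
=\frac{\pi-\vartheta}{2\pi}\sin\vartheta.
\end{align*}
The right-hand side is unchanged if $\vartheta$ is replaced by $2\pi-\vartheta$. Hence
by (\ref{q}) and $G_1*G_1=G_2$,
\begin{align*}
\int_{\R^2}q^1\,dy=\sum_{j<k}\theta_j\theta_k\sin\vartheta_{jk}
-\frac1\pi\sum_{j<k}\theta_j\theta_k\vartheta_{jk}\sin\vartheta_{jk}.
\end{align*}
The first sum is twice the area of the polygon. By symmetry, the second one equals
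$\sum_k\theta_k\vartheta_k\sum_j\theta_j\sin\vartheta_{jk}$, which vanishes because
$\sum_j\theta_j\tau_j=0$.

\medskip

{\sc Step} 3. Proof of (\ref{mainS}). Let $\omega$ be the volume of the unit ball in
$\R^{d-2}$. For $R>0$ set
\begin{align*}
Q_{R,s}(x):=\frac1{\omega(R\sqrt s)^{d-2}}\int_{B_{R\sqrt s}(x)}q^s\,dy,\qquad
Q(x):=\liminf_{R\uparrow\infty}\liminf_{s\downarrow0}Q_{R,s}(x).
\end{align*}
Let $K\subset J$ be a finite disjoint union of compact subsets of
$(d-2)$-dimensional $C^1$ submanifolds. Then
$\Ha^{d-2}(K\cap B_\rho(y))\le(1+o(1))\omega\rho^{d-2}$ as $\rho\downarrow0$, uniformly
in $y$. By Fubini's theorem, (\ref{tartar}), and Fatou's lemma,
$\int_KQ\,d\Ha^{d-2}\le M^2-|\bar S|^2$. Since $J$ is countably rectifiable, the same
holds with $J$ in place of $K$.

It remains to show $Q(x)\ge2\alpha(x)$ if all tangent cones at $x$ are books. The
number $Q_{R,s}(x)$ equals $Q_{R,1}(0)$ for the varifold blown up at $x$ by
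$1/\sqrt s$. By (\ref{q}), the latter is lower semicontinuous under varifold
convergence. Therefore
\begin{align*}
\liminf_{s\downarrow0}Q_{R,s}(x)\ge\min_{\mathcal C}
\int_{\{|y|<R\}}q^1(y)\Big(1-\frac{|y|^2}{R^2}\Big)^{\frac{d-2}2}dy,
\end{align*}
where $y\in\R^2$ and $\mathcal C$ runs through the compact set of tangent cones at $x$.
The integrals are lower semicontinuous in $\mathcal C$ and increase to (\ref{book}) as
$R\uparrow\infty$. Hence their minima increase to $2\alpha(x)$.

\medskip

{\sc Step} 4. Proof of (\ref{sharp}). A point with $\Theta\notin\Z$ belongs to $J$. If a
tangent cone there is a book, then $\sum_j\theta_j=2\Theta$ is odd. After subdivision,
the force polygon has an odd number of sides of length one. By \cite{BKM}, the area
of such a polygon is at least $\frac{\sqrt3}4$. So (\ref{sharp}) follows from
(\ref{mainS}).

To see that the constant is optimal, join the Fermat point of the triangle with
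corners $(0,0),(1,0),(0,1)$ to these corners by segments of lengths
$\ell_1,\ell_2,\ell_3$. In $\T^2$ this is a stationary network with two triple
junctions. The area of the triangle is
$\frac12=\frac{\sqrt3}4\sum_{j<k}\ell_j\ell_k$, so that
$M^2-|\bar S|^2=\frac32\sum_{j<k}\ell_j\ell_k=\sqrt3$. Thus equality holds in
(\ref{sharp}), and likewise for the product of this network with $\T^{d-2}$.

\bigskip

{\sc Proof of Proposition \ref{PrKey}}.\nopagebreak

We drop the superscript $s$, so that $\mu>0$, $S$, and $u\ge M$ now denote smooth
periodic functions. With $f:=G_s*(F\mu)$ they satisfy
\begin{align*}
\nabla\cdot(\mu\Id-S)=f,\qquad\Delta u=M-\mu.
\end{align*}
Let $v:=\log u$. Testing the first equation with $\nabla v$ gives
\begin{align}\label{test}
\int S:\nabla^2v=\int\big(\mu\Delta v+f\cdot\nabla v\big).
\end{align}
Next we multiply Bochner's formula
$|\nabla^2v|^2=\frac12\Delta|\nabla v|^2-\nabla v\cdot\nabla\Delta v$ by $u$. Using
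$u\nabla v=\nabla u$ and integrating by parts, we obtain
\begin{align}\label{bochner}
\int u|\nabla^2v|^2=\int(M-\mu)\Big(\frac12|\nabla v|^2+\Delta v\Big).
\end{align}
By (\ref{test}) and (\ref{bochner}),
\begin{align*}
\int\frac{|S+u\nabla^2v|^2}u
=\int\Big(\frac{|S|^2}u+(M+\mu)\Delta v+\frac{M-\mu}2|\nabla v|^2+2f\cdot\nabla v\Big).
\end{align*}
Inserting $\Delta v=\frac{M-\mu}u-|\nabla v|^2$, we arrive at the identity
\begin{align}\label{identity}
\int\frac{\mu^2-|S|^2}u&+\int\frac{|S+u\nabla^2v|^2}u+\int\frac{3\mu+M}2|\nabla v|^2\nonumber\\
&=\int\frac{M^2}u+2\int f\cdot\nabla v.
\end{align}
The first term on the right is at most $M$. For the second one we use
$2f\cdot\nabla v\le\frac32\mu|\nabla v|^2+\frac23|f|^2/\mu$. By the Cauchy--Schwarz
inequality for the convolution, $\int|f|^2/\mu$ is bounded by the integral of
$|F|^2$ against the original measure. This proves (\ref{key}).

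\bigskip

{\sc Proof of Lemma \ref{LePack}}.\nopagebreak

{\sc Step} 1. We claim that $A=\nu\otimes\nu$ holds $\lambda$-almost everywhere. Let
$\Gamma$ be a $C^1$ hypersurface, given in an open set as $\{g=0\}$ with $\nabla g\ne0$,
and let $\zeta$ be a smooth vector field supported in that set. We test
(\ref{balance}) with $\xi=\delta\arctan(g/\delta)\,\zeta$. As $\delta\downarrow0$, $\xi$
tends to zero uniformly, while $\nabla\xi$ stays bounded and converges pointwise to
$\mathbf 1_\Gamma\,\zeta\otimes\nabla g$. Hence
$\int_\Gamma\zeta\cdot(\Id-A)\nabla g\,d\mu=0$. So $\mu$-almost everywhere on $\Gamma$,
the normal of $\Gamma$ is an eigenvector of $A$ with eigenvalue one. Because of
$|A|\le1$, all other eigenvalues vanish. The claim follows since $\lambda\le\Lambda\mu$
is carried by countably many such $\Gamma$, whose normals agree with $\pm\nu$
$\lambda$-almost everywhere.

\medskip

{\sc Step} 2. The first term in (\ref{pack}). Let $s:=r^2$ and $y\in B_{r/2}(x)$.
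Restricting the integration in (\ref{q}) to $B_r(x)\times B_r(x)$ and using Step 1,
we get
\begin{align*}
q^s(y)\ge c\,\Lambda^{-2}r^{-2}X_r(x).
\end{align*}
On the other hand, $G_s(y-\cdot)\le CG_{2s}(x-\cdot)$, and $\Delta N\le1$ implies
$G_{2s}*N\le N+s$. Thus
\begin{align*}
u^s(y)\le Cu^{2s}(x)\le C(u(x)+sM)\le Cu(x).
\end{align*}
We integrate $q^s/u^s$ over the disjoint balls $B_{r/2}(x_k)$ and apply Proposition
\ref{PrKey}. This gives
\begin{align}\label{pack1}
\sum_kr^{d-2}\frac{X_r(x_k)}{u(x_k)}\le B:=C\Lambda^2\Big(M+\int|F|^2d\mu\Big).
\end{align}

\medskip

{\sc Step} 3. The second term in (\ref{pack}). For $m\in\Z$ and integers $j\ge4$, let
$Z_{m,j}$ be the Borel set of those $x$ with $X_r(x)/u(x)\ge2^m$ for all
$r\le\frac1j$. By (\ref{pack1}), a maximal $r$-separated subset of $Z_{m,j}$ has at most
$2^{-m}Br^{2-d}$ points, and the balls of radius $r$ around them cover $Z_{m,j}$. Hence
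$\Ha^{d-2}(Z_{m,j})\le C2^{-m}B$. These sets increase with $j$, and their union
contains $\{X_0/u>2^m\}$. In particular, $X_0/u$ is finite $\Ha^{d-2}$-almost
everywhere.

Now fix $j$ and finitely many compact sets
$K_m\subset Z_{m,j}\cap\{2^m<X_0/u\le2^{m+1}\}$. They have positive mutual distance.
So for small $r$, the union of maximal $r$-separated subsets of the $K_m$ is
$r$-separated. Applying (\ref{pack1}) and letting $r\downarrow0$, we obtain
$\sum_m2^m\Ha^{d-2}(K_m)\le CB$. By inner regularity and $j\uparrow\infty$, this yields
$\int X_0/u\,d\Ha^{d-2}\le CB$.

\bigskip

{\sc Proof of Lemma \ref{LeHardy}}.\nopagebreak

We may take $x=0$. With $\beta$ from (\ref{beta}), our assumption gives
$d-\beta-\tr A\ge c>0$. Let $\rho(y):=(|y|^2+\delta^2)^{1/2}$ with $0<\delta\le1$. Since
$A\ge0$,
\begin{align*}
(\Id-A):\nabla(\rho^{-\beta}y)
=\rho^{-\beta}\Big(d-\beta\frac{|y|^2}{\rho^2}-\tr A+\beta\frac{y\cdot Ay}{\rho^2}\Big)
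\ge c\rho^{-\beta}.
\end{align*}
We test (\ref{balance}) with $\xi=\varphi\rho^{-\beta}y$, where
$\varphi\in C_0^\infty(B_{1/2})$ is a cut-off function with $\varphi=1$ on $B_{1/4}$.
This gives
\begin{align*}
c\int\varphi\rho^{-\beta}d\mu\le CM+\int\varphi|F|\rho^{1-\beta}d\mu,
\end{align*}
and then by Young's inequality
\begin{align*}
\int\varphi\rho^{-\beta}d\mu\le CM+C\int\varphi|F|^2\rho^{2-\beta}d\mu.
\end{align*}
We have $2-\beta\ge0$ for $d\le4$, and $2-\beta=4-d$ for $d\ge5$. The claim follows from
(\ref{beta}) by letting $\delta\downarrow0$.

\bigskip

{\sc Proof of Proposition \ref{PrT}}.\nopagebreak

{\sc Step} 1. Notation and a priori estimates. For a fixed index $l$, which we
suppress when no confusion can arise, let $\eta:=\gamma_lh$ and
\begin{align*}
\sigma(x,y):=\chi^n(x)\cdot a^l\chi^n(y).
\end{align*}
This function is symmetric and satisfies the triangle inequality. Since $a^l$ is
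negative semi-definite on $(1,\dots,1)^\perp$, there is a linear map $\mathsf B$ with
$-v\cdot a^lw=2\,\mathsf Bv\cdot\mathsf Bw$ on that subspace. In terms of the bounded
function $b^n:=\mathsf B(\chi^n-e_1)$ we have
\begin{align}\label{embed}
\sigma(x,y)=|b^n(x)-b^n(y)|^2.
\end{align}
For $t\in[nh,(n+1)h)$ we write the energy density, and define a matrix field $S_h$, as
\begin{align*}
\mu_h(t,x)&=\frac1{\sqrt h}\sum_l\int G_\eta(z)\,\sigma(x,x-z)\,dz,\\
S_h(t,x)&:=\frac1{\sqrt h}\sum_l\int\Big(\frac{z\otimes z}\eta-\Id\Big)G_\eta(z)\,\sigma(x,x-z)\,dz.
\end{align*}

We recall the energy estimate of \cite{EO}. Consider the symmetric bilinear form
$\langle v,w\rangle:=h^{-1/2}\int v\cdot K_h*w$. By (\ref{scheme}),
$\langle\chi^n,\chi^{n-1}\rangle\le\langle\chi^{n-1},\chi^{n-1}\rangle$. This is
equivalent to $\langle\chi^n,\chi^n\rangle+d_n\le\langle\chi^{n-1},\chi^{n-1}\rangle$, where
\begin{align*}
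d_n:=-\langle\chi^n-\chi^{n-1},\chi^n-\chi^{n-1}\rangle
=\frac2{\sqrt h}\sum_l\int|G_{\eta/2}*(b^n-b^{n-1})|^2.
\end{align*}
Since $\int|\chi^0-\chi^0(\cdot-z)|\le|z|E_0$, we conclude
\begin{align}\label{apriori}
\sup_t\int\mu_h(t)\,dx+\sum_{n\ge1}d_n\le CE_0.
\end{align}
In particular $\mu=\mu_tdt$ with $\mu_t(\T^d)\le CE_0$.

The function $g(z):=\eta^{-1/2}\int\sigma(x,x-\sqrt\eta z)\,dx$ is subadditive, and
$\int G_1g\le CE_0$ by (\ref{apriori}). Averaging $g(z)\le g(w)+g(z-w)$ over $|w|\le1$
bounds $g$ on the unit ball. By subadditivity again,
\begin{align}\label{growth}
g(z)\le CE_0(1+|z|).
\end{align}
Hence $S_h$ is bounded in $L^1$, and we may assume $S_h\rightharpoonup S$ as measures.

\medskip

{\sc Step} 2. The constraint (\ref{cone}). We claim that for every unit vector $e$,
\begin{align}\label{conemeas}
e\cdot Se\ge0\quad\mbox{and}\quad\tr S+e\cdot Se\le2\mu\quad\mbox{as measures}.
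\end{align}
This implies $S=A\mu$ with $A$ as in (\ref{cone}). It is enough to test
(\ref{conemeas}) with squares $\varphi^2$ of smooth functions, and to consider one
time and one index $l$. In this step, error terms may depend on $\varphi$ and $E_0$,
but they are uniform in time. Set
\begin{align*}
f(z):=\frac1{\sqrt\eta}\int\varphi^2(x)\,\sigma(x,x-\sqrt\eta z)\,dx.
\end{align*}
Up to the factor $\sqrt{\gamma_l}$, the contributions to $\int\varphi^2\mu_h$ and
$\int\varphi^2S_h$ are
\begin{align*}
m:=\int G_1f\,dz\quad\mbox{and}\quad\Sigma:=\int(z\otimes z-\Id)G_1f\,dz.
\end{align*}
We use two properties of $f$, one from the triangle inequality and one from
(\ref{embed}).

By the triangle inequality, a shift in $x$, and (\ref{growth}),
\begin{align*}
f(z+z')\le f(z)+f(z')+O\big(\sqrt h\,|z|(1+|z'|)\big).
\end{align*}
For $\tau>0$ we choose $z=\tau'e$, $z'=(\tau-\tau')e$ and integrate over
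$\tau'\in(0,\tau)$, which gives
\begin{align*}
\tau f(\tau e)\le2\int_0^\tau f(\tau'e)\,d\tau'+O\big(\sqrt h(1+\tau^3)\big).
\end{align*}
We multiply by $\tau e^{-\tau^2/2}=-\frac d{d\tau}e^{-\tau^2/2}$ and integrate. Doing the
same for $-e$, we obtain
\begin{align}\label{line}
\frac1{\sqrt{2\pi}}\int_\R(2-\tau^2)e^{-\tau^2/2}f(\tau e)\,d\tau\ge-O(\sqrt h).
\end{align}

Next, with $y=x-\sqrt\eta z$ and $b=b^n$, we have the algebraic identity
\begin{align*}
|(\varphi b)(x)-(\varphi b)(y)|^2&=\varphi(x)\varphi(y)|b(x)-b(y)|^2\\
&\quad+\big(\varphi(x)-\varphi(y)\big)\big((\varphi|b|^2)(x)-(\varphi|b|^2)(y)\big).
\end{align*}
The $x$-integral of the last term equals
\begin{align*}
\int\varphi|b|^2\big(2\varphi-\varphi(\cdot-\sqrt\eta z)-\varphi(\cdot+\sqrt\eta z)\big)dx=O(h|z|^2).
\end{align*}
In the first term on the right we replace $\varphi(y)$ by $\varphi(x)$, estimating the
error by (\ref{growth}). Parseval's identity for $\varphi b$ then yields
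\begin{align}\label{spectral}
f(z)=\sum_pc_p\big(1-\cos(p\cdot z)\big)+O\big(\sqrt h(1+|z|^2)\big),
\end{align}
where $p$ runs through $2\pi\sqrt\eta\,\Z^d$ and the $c_p\ge0$ are summable.

We insert (\ref{spectral}) into $m$, $\Sigma$, and (\ref{line}). Writing $p_1:=p\cdot e$,
we find, up to errors $O(\sqrt h)$,
\begin{align}\label{symbols}
m=\sum_pc_p\big(1-e^{-|p|^2/2}\big),\qquad\Sigma=\sum_pc_p\,p\otimes p\,e^{-|p|^2/2},
\end{align}
and
\begin{align}\label{line2}
\sum_pc_p\big(1-(1+p_1^2)e^{-p_1^2/2}\big)\ge0.
\end{align}
The first part of (\ref{conemeas}) is clear from (\ref{symbols}). The second part
follows from (\ref{symbols}), (\ref{line2}), and the elementary inequality
\begin{align*}
2\big(1-e^{-|p|^2/2}\big)-(|p|^2+p_1^2)e^{-|p|^2/2}\ge2\big(1-(1+p_1^2)e^{-p_1^2/2}\big).
\end{align*}
With $w:=\frac12(|p|^2-p_1^2)\ge0$, the latter is equivalent to
$(1+p_1^2)e^w\ge1+p_1^2+w$.

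\medskip

{\sc Step} 3. The balance of forces. The computations in this step follow
\cite{LO1,LO}. Let $\xi$ be a smooth vector field and $n\ge1$. Almost everywhere on
$\{\chi_i^n=1\}$, the Lipschitz function $\min_j\psi_j^n$ and its gradient agree with
$\psi_i^n$ and its gradient. Hence
$\sum_i\int\chi_i^n\nabla\cdot(\xi\psi_i^n)=\int\nabla\cdot(\xi\min_j\psi_j^n)=0$, that is,
\begin{align}\label{EL}
\frac2{\sqrt h}&\sum_i\int\chi_i^n\,\nabla\cdot\big(\xi(K_h*\chi^n)_i\big)\nonumber\\
&=\frac2{\sqrt h}\sum_i\int\chi_i^n\,\nabla\cdot\big(\xi(K_h*(\chi^n-\chi^{n-1}))_i\big).
\end{align}
By the symmetry $(x,z)\mapsto(x-z,-z)$, the left-hand side equals
\begin{align*}
\frac1{\sqrt h}\sum_l\iint\sigma(x,x-z)\Big(2\nabla\cdot\xi(x)
-\big(\xi(x)-\xi(x-z)\big)\cdot\frac z\eta\Big)G_\eta(z)\,dz\,dx.
\end{align*}
By Taylor's formula and (\ref{growth}), this is
\begin{align*}
\int(\mu_h\Id-S_h):\nabla\xi\,dx+O\big(\sqrt h\,E_0\sup|\nabla^2\xi|\big).
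\end{align*}

On the right-hand side of (\ref{EL}) we may replace the first factor $\chi^n$ by
$\chi^n-e_1$. By the definition of $\mathsf B$ and $G_\eta=G_{\eta/2}*G_{\eta/2}$, it
becomes
\begin{align*}
\frac4{\sqrt h}\sum_l\int w\cdot G_{\eta/2}*(b^n-b^{n-1})\,dx,
\end{align*}
where
\begin{align*}
w(x):=-\int\big(b^n(y)-b^n(x)\big)\,\nabla_y\cdot\big(\xi(y)G_{\eta/2}(x-y)\big)\,dy.
\end{align*}
Here we subtracted $b^n(x)$ at no cost, since a divergence integrates to zero. That
divergence is bounded by $C(h^{-1/2}|\xi(x)|+\sup|\nabla\xi|)G_\eta(x-y)$. So by Jensen's
inequality and (\ref{embed}),
\begin{align*}
|w|^2\le\frac C{\sqrt h}\big(|\xi|^2+h\sup|\nabla\xi|^2\big)\mu_h.
\end{align*}
Therefore the absolute value of the right-hand side of (\ref{EL}) is at most
\begin{align*}
C\Big(\frac{d_n}h\Big)^{\frac12}\Big(\int\big(|\xi|^2+h\sup|\nabla\xi|^2\big)\mu_h\,dx\Big)^{\frac12}.
\end{align*}

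Now let $\xi\in C_0^\infty((0,T)\times\T^d)^d$. We integrate in time, use the
Cauchy--Schwarz inequality and (\ref{apriori}), and let $h\downarrow0$. This gives
\begin{align*}
\Big|\int(\nabla\cdot\xi-A:\nabla\xi)\,d\mu\Big|\le C\sqrt{E_0}\Big(\int|\xi|^2d\mu\Big)^{\frac12}.
\end{align*}
The Riesz representation theorem provides $F$ with $\int|F|^2d\mu\le CE_0$. Since
$C^1(\T^d)$ is separable, (\ref{balance}) holds for almost every $t$ and all $\xi$.

\medskip

{\sc Step} 4. Comparison with the interfaces of $\chi$. Take $l=1$. We have
$|\chi_i^n(x)-\chi_i^n(y)|\le C\sigma(x,y)$ and $|\nabla G_{\eta/2}|\le Ch^{-1/2}G_\eta$.
Because $\nabla G_{\eta/2}$ has mean zero, it follows that
\begin{align*}
|\nabla G_{\eta/2}*\chi_{h,i}|\le C\mu_h.
\end{align*}
By (\ref{conv}), $G_{\eta/2}*\chi_{h,i}\to\chi_i$ in $L^1$. Hence
$|\int\chi_i\nabla\cdot\xi\,dx\,dt|\le C\int|\xi|\,d\mu$ for all test fields $\xi$, which
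gives $|\nabla\chi_i(t)|\le C\mu_t$ for almost every $t$.

\begin{thebibliography}{99}

\bibitem{Allard}
W.~K. Allard.
On the first variation of a varifold.
{\em Ann. of Math.}, 95:417--491, 1972.

\bibitem{AA}
W.~K. Allard and F.~J. Almgren.
The structure of stationary one dimensional varifolds with positive density.
{\em Invent. Math.}, 34:83--97, 1976.

\bibitem{BKM}
K.~B\"or\"oczky, G.~Kert\'esz, and E.~Makai, Jr.
The minimum area of a simple polygon with given side lengths.
{\em Period. Math. Hungar.}, 39:33--49, 1999.

\bibitem{Brakke}
K.~A. Brakke.
{\em The motion of a surface by its mean curvature}.
Princeton University Press, 1978.

\bibitem{CKSTT}
J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao.
Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$.
{\em Comm. Pure Appl. Math.}, 57:987--1014, 2004.

\bibitem{DS}
D.~De Gennaro and S.~Stuvard.
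The Brakke-BV structure of flat flows.
arXiv:2610.15511, 2026.

\bibitem{DGPR}
G.~De Philippis, L.~Gennaioli, A.~Pigati, and F.~Rindler.
Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael-Simon inequality.
arXiv:2609.34573, 2026.

\bibitem{EO}
S.~Esedo\u{g}lu and F.~Otto.
Threshold dynamics for networks with arbitrary surface tensions.
{\em Comm. Pure Appl. Math.}, 68:808--864, 2015.

\bibitem{Huisken}
G.~Huisken.
Asymptotic behavior for singularities of the mean curvature flow.
{\em J. Differential Geom.}, 31:285--299, 1990.

\bibitem{Ilmanen}
T.~Ilmanen.
Convergence of the Allen-Cahn equation to Brakke's motion by mean curvature.
{\em J. Differential Geom.}, 38:417--461, 1993.

\bibitem{KT}
L.~Kim and Y.~Tonegawa.
On the mean curvature flow of grain boundaries.
{\em Ann. Inst. Fourier}, 67:43--142, 2017.

\bibitem{KT2}
L.~Kim and Y.~Tonegawa.
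Existence and regularity theorems of one-dimensional Brakke flows.
{\em Interfaces Free Bound.}, 22:505--550, 2020.

\bibitem{LL}
T.~Laux and J.~Lelmi.
De Giorgi's inequality for the thresholding scheme with arbitrary mobilities and surface tensions.
{\em Calc. Var. Partial Differential Equations}, 61, 2022.

\bibitem{LO1}
T.~Laux and F.~Otto.
Convergence of the thresholding scheme for multi-phase mean-curvature flow.
{\em Calc. Var. Partial Differential Equations}, 55, 2016.

\bibitem{LO2}
T.~Laux and F.~Otto.
Brakke's inequality for the thresholding scheme.
{\em Calc. Var. Partial Differential Equations}, 59, 2020.

\bibitem{LO}
T.~Laux and F.~Otto.
The thresholding scheme for mean curvature flow and de Giorgi's ideas for minimizing movements.
arXiv:1910.11442, 2019.

\bibitem{LT}
T.~Laux and K.~Takasao.
Convergence of a vector-valued Allen-Cahn system to Brakke's multiphase mean curvature flow.
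arXiv:2608.26842, 2026.

\bibitem{MBO}
B.~Merriman, J.~K. Bence, and S.~J. Osher.
Diffusion generated motion by mean curvature.
CAM Report 92-18, UCLA, 1992.

\bibitem{NV}
A.~Naber and D.~Valtorta.
The singular structure and regularity of stationary varifolds.
{\em J. Eur. Math. Soc.}, 22:3305--3382, 2020.

\bibitem{OAI}
OpenAI.
A codimension-one bound for the singular set of a stationary integral varifold.
Preprint, github.com/openai/math, 2026.

\bibitem{SE}
T.~Salvador and S.~Esedo\u{g}lu.
A simplified threshold dynamics algorithm for isotropic surface energies.
{\em J. Sci. Comput.}, 79:648--669, 2019.

\bibitem{Serre}
D.~Serre.
Hard spheres dynamics: weak vs strong collisions.
{\em Arch. Ration. Mech. Anal.}, 240:243--264, 2021.

\bibitem{Simon}
L.~Simon.
Cylindrical tangent cones and the singular set of minimal submanifolds.
{\em J. Differential Geom.}, 38:585--652, 1993.

\bibitem{ST}
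S.~Stuvard and Y.~Tonegawa.
On the existence of canonical multi-phase Brakke flows.
{\em Adv. Calc. Var.}, 17:33--78, 2024.

\bibitem{Tartar}
L.~Tartar.
Estimations fines des coefficients homog\'en\'eis\'es.
In {\em Ennio De Giorgi Colloquium}, Res. Notes in Math. 125, pages 168--187. Pitman, 1985.

\bibitem{Taylor}
J.~E. Taylor.
The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces.
{\em Ann. of Math.}, 103:489--539, 1976.

\bibitem{Tonegawa}
Y.~Tonegawa.
{\em Brakke's mean curvature flow: an introduction}.
Springer, 2019.

\bibitem{TW}
Y.~Tonegawa and N.~Wickramasekera.
The blow up method for Brakke flows: networks near triple junctions.
{\em Arch. Ration. Mech. Anal.}, 221:1161--1222, 2016.

\end{thebibliography}

\end{document}
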